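\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Problem}[Theorem]{Problem}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bk}{\mathbf{k}}

\title{On the clustering of the values of a random polynomial modulo one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $P$ be a polynomial of degree $d$ with uniformly random coefficients
modulo $1$, and let $A$ be any set of $N$ integers of size $N^{O(1)}$. We prove
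that the number of $x\in A$ for which $P(x)$ falls in a given arc of length
$2/N$ has $K$-th moment $O(N^{\eps})$, where $K=(d+1)(d+2)/2$. This exponent is
best possible for every $d$, whereas the independence of the values of $P$
accounts for only $d+1$ moments. It follows that polynomial hashing modulo a
large prime has expected maximum load $O(N^{1/K+\eps})$, in place of the
classical $O(N^{1/(d+1)})$.

We also show that almost every polynomial of degree $d$ has Poissonian
$\ell$-point correlations for all $\ell\leqslant 3d(d+1)/20+1/2$. Up to the
constant, this is the largest range in which the variance of the correlation
function tends to zero. The proofs combine a refined form of decoupling for the
moment curve with Lagrange interpolation.
\end{abstract}
\maketitle

\section{Introduction}
Let $A$ be a set of $N$ integers in $[1,U]$, and let
\[
P(x)=\alpha_0+\alpha_1x+\dots+\alpha_dx^d,
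\]
where $d\geqslant1$ is fixed and $\alpha_0,\dots,\alpha_d$ are independent and
uniformly distributed on $\T=\R/\Z$. We study how tightly the $N$ points
$P(x)$ mod $1$, $x\in A$, can cluster. For $H>0$ put
\[
W_H=W_H(P)=\vert\{x\in A:\Vert P(x)\Vert\leqslant 1/H\}\vert .
\]
The case of most interest is $H=N$, where the window is as long as the mean
spacing, up to a factor of $2$.

If the points were independent, then $W_N$ would be asymptotically Poisson and
each of its moments would be bounded. Any $d+1$ of the points are independent,
so $\E W_N^{d+1}\ll1$. On the other hand, any $d+2$ of them satisfy a linear
relation with integer coefficients, and so the higher moments depend on the
arithmetic of $A$. This raises the following question.

\begin{Problem}\label{problem}
What is the largest $K$ such that $\E W_N^K\ll_\eps U^\eps$ for all sets $A$
and all $\eps>0$?
\end{Problem}

For $d=1$ the answer is $3$, which is one more than independence provides. The
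count of colliding triples lies behind a theorem of Konyagin--Ruzsa--Schlag
\cite{KRS}, who showed in their work on a problem of Koml\'os that a typical
dilate of $A$ has $O(N^{1/3+\eps})$ points in every arc of length $1/N$.
Knudsen \cite{Kn} obtained the same exponent $1/3$ for linear hashing. For
$d\geqslant2$ we know of no earlier result for general $A$ that goes beyond
$d+1$ moments.

Our main result solves Problem \ref{problem} in every degree. Throughout the
paper we write
\[
\kappa=\frac{d(d+1)}2,\qquad K=\kappa+d+1=\frac{(d+1)(d+2)}2 .
\]

\begin{Theorem}[Main Theorem]\label{main}
Let $d\geqslant1$ and $\eps>0$. For every set $A$ of $N$ integers in $[1,U]$
and every $M\geqslant1$ we have
\[
\Prob(W_N\geqslant M)\ll_{d,\eps}U^\eps M^{-K}.
\]
In particular $\E W_N^K\ll_{d,\eps}U^\eps$.
\end{Theorem}

\noindent No larger exponent is admissible, even for $A=\{1,\dots,N\}$ (see
Appendix \ref{appB}).

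One reason to care about these moments comes from computer science. The standard
$(d+1)$-wise independent hash function, going back to Wegman--Carter \cite{WC},
sends a key $x$ to the bin
\begin{equation}\label{hash}
\big((b_0+b_1x+\dots+b_dx^d)\bmod p\big)\bmod N,
\end{equation}
where $p$ is prime and the $b_j$ are independent uniform residues modulo $p$.
The \emph{maximum load} is the largest number of keys sent to a single bin.
Independence bounds its expectation by $O(N^{1/(d+1)})$, and no better bound
holds for all $(d+1)$-wise independent families \cite{KS}. Polynomials modulo a
large prime turn out to do much better.

\begin{Corollary}\label{load}
Let $d$, $\eps$ and $A$ be as in Theorem \ref{main}. Let $L$ be either
\begin{enumerate}
\item[(a)] the largest number of $x\in A$ for which $P(x)$ lies in a common arc
of length $1/N$, or
\item[(b)] the maximum load of \eqref{hash} on $A$, where $p>KNU^d$.
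\end{enumerate}
Then $\E L\leqslant(\E L^K)^{1/K}\ll_{d,\eps}U^\eps N^{1/K}$.
\end{Corollary}

\noindent Thus, for keys of size $N^{O(1)}$, the exponent falls from $1/3$ to
$1/6$ for quadratics, and from $1/4$ to $1/10$ for cubics.

A second reason comes from the study of local statistics. Here one asks for
asymptotic formulae, which are usually expressed as follows.

\begin{Definition}[Correlation functions]
Let $(a_n)_{n=1}^\infty$ be a strictly increasing sequence of positive
integers, let $\ell\geqslant2$, and let $f:\R^{\ell-1}\to\R$ be compactly
supported. Define
\[
R_\ell(P,N,f)=\frac1N\sum_{\substack{n_1,\dots,n_\ell\leqslant N\\
\text{distinct}}}\ \sum_{\mathbf m\in\Z^{\ell-1}}
f\Big(\big(N(P(a_{n_i})-P(a_{n_\ell})+m_i)\big)_{i<\ell}\Big).
\]
The sequence $(P(a_n))$ has Poissonian $\ell$-point correlations if
$R_\ell(P,N,f)\to\int f$ as $N\to\infty$ whenever $f$ is the indicator function
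of a box.
\end{Definition}

In line with the Berry--Tabor conjecture \cite{BT}, one expects $(P(n))$ to
have Poissonian correlations of every order for almost every $P$ of degree
$d\geqslant2$. Rudnick--Sarnak \cite{RS} proved this for $\ell=2$, even for the
monomials $\alpha n^d$, and Marklof--Yesha \cite{MY} treated the pair
correlation of quadratics under an explicit diophantine condition. Recently
Lutsko--Rome--Technau \cite{LRT} used the determinant method to handle
$\alpha n^d$, for almost all $\alpha$, when $d$ is sufficiently large in terms
of $\ell$. When all the coefficients are random, independence settles the range
$2\ell\leqslant d+1$. We obtain a range that grows quadratically with $d$.

\begin{Theorem}[Correlations]\label{corr}
Suppose that $a_n\ll n^{O(1)}$ and that
\[
2\leqslant\ell\leqslant\frac{3d(d+1)}{20}+\frac12 .
\]
Then there is a $\delta>0$ such that
\begin{equation}\label{variance}
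\E\Big\vert R_\ell(P,N,f)-\int f\Big\vert^2\ll_f N^{-\delta}
\end{equation}
for every smooth compactly supported $f$. Moreover, for almost every $P$ the
sequence $(P(a_n))$ has Poissonian $\ell$-point correlations.
\end{Theorem}

\noindent For instance, $a_n$ may be $n$ or the $n$-th prime. For $a_n=n$ the
left-hand side of \eqref{variance} does not tend to zero once
$2\ell\geqslant K+1$, so the constant $3/20$ in this estimate cannot be raised
beyond $1/4$. We do not prove the conjecture for all $\ell$.

Let us sketch the proof of Theorem \ref{main}. The exponent $K$ arises in two
parts. We first consider a much wider window, which is expected to contain
slightly fewer than $M$ points, and show that it contains $M$ points with
probability at most about $M^{-\kappa}$. We then observe that most clusters in
a narrow window are controlled by $d+1$ of their members. If the values of $P$
at these members are moved freely within the wide window, a positive proportion
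of the cluster stays inside it. Hence a cluster is about $M^{d+1}$ times less
likely in the narrow window than in the wide one.

The first step rests on the decoupling theorem of Bourgain--Demeter--Guth
\cite{BDG}, which is the only deep result that we quote. We need it in a refined
form, of the kind introduced by Guth--Iosevich--Ou--Wang \cite{GIOW} (see
\cite{CIW} for a weighted formulation), and we combine it with the high--low
method of Guth--Solomon--Wang \cite{GSW}. Decoupling has been applied in a
related way to slabs attached to a non-degenerate curve by Gan--Guo--Wang
\cite{GGW}.

The paper is arranged as follows. Section \ref{secred} reduces Theorem
\ref{main} to an estimate for wide windows. That estimate is proved in Section
\ref{secwide}, assuming a decoupling lemma which is established in Section
\ref{secdec}. Section \ref{seccorr} contains the proof of Theorem \ref{corr}.
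The two appendices give the routine deduction of Corollary \ref{load} and the
example which limits both theorems.\\

\noindent\textbf{Notation}: We write $e(t)=e^{2\pi it}$, and $\Vert t\Vert$ for
the distance from $t$ to the nearest integer. For a vector, $\vert\cdot\vert$
is the supremum norm. The group of real polynomials of degree at most $d$,
modulo those with integer coefficients, is $\mathcal P\cong\T^{d+1}$. Implied
constants may depend on $d$, on $\eps$ and on any parameter that has been
declared fixed. We fix a Schwartz function $\phi\geqslant1_{[-1,1]}$ whose
Fourier transform is supported in $[-1,1]$, and set
\[
F_H(t)=\sum_{n\in\Z}\phi(H(t+n))=\frac1H\sum_{k\in\Z}\widehat\phi(k/H)e(kt).
\]
Thus $F_H\geqslant0$, and $F_H(t)\geqslant1$ when $\Vert t\Vert\leqslant1/H$.

\section{Reduction to wide windows}\label{secred}
We shall deduce Theorem \ref{main} from the following estimate.

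\begin{Theorem}\label{wide}
Let $\eps>0$, let $1\leqslant H\leqslant N$, and let $M\geqslant U^\eps N/H$.
Then
\[
\Prob(W_H\geqslant M)\ll U^\eps\,\frac NH\,M^{-\kappa-1}.
\]
\end{Theorem}

Taking $H=N$ here would give the exponent $\kappa+1$. The remaining $d$ powers
of $M$ come from the next lemma, in which $c_0=1/(2(d+2)^2)$.

\begin{Lemma}\label{thicken}
Let $M\geqslant d+2$ be an integer, and let $1\leqslant H\leqslant N/(2d+4)$.
Then
\[
M^{d+1}\,\Prob(W_N\geqslant M)\ll\Big(\frac HN\Big)^{d+1}
\E\big(W_H^{d+1}1_{W_H\geqslant c_0M}\big).
\]
\end{Lemma}

\begin{proof}
For a set $X=\{x_0,\dots,x_d\}$ of $d+1$ integers, let $L_0,\dots,L_d$ be the
Lagrange polynomials, so that $L_i(x_j)=1_{i=j}$. Say that $X$ \emph{dominates}
$y$ if $\vert L_i(y)\vert\leqslant1$ for every $i$. Each $L_i(y)$ is a ratio of
two Vandermonde determinants, the denominator being that of $X$. Therefore,
among any $d+2$ distinct integers, a subset of size $d+1$ with the largest
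Vandermonde determinant dominates the remaining element.

It follows that a set $S$ of $M$ integers contains at least
\[
\binom M{d+2}\geqslant2c_0M\binom M{d+1}
\]
pairs $(X,y)$ in which $X$ dominates $y$. Each $X$ occurs in at most $M$ pairs,
so at least $c_0\binom M{d+1}$ of the sets $X\subset S$ dominate at least
$c_0M$ elements of $S$. For $X\subset A$, let $E_X$ be the event that
$\Vert P(x)\Vert\leqslant1/N$ for all $x\in X$, and that
$\Vert P(y)\Vert\leqslant1/N$ for at least $c_0M$ of the elements $y\in A$
dominated by $X$. We have shown that
\begin{equation}\label{sumX}
M^{d+1}\,\Prob(W_N\geqslant M)\ll\sum_X\Prob(E_X).
\end{equation}

Fix $X$. The map $P\mapsto(P(x_0),\dots,P(x_d))$ is a homomorphism from
$\mathcal P$ onto $\T^{d+1}$ with finite kernel $Z$. Every $P\in\mathcal P$ has
a unique expression
\[
P=z+\sum_{i=0}^dt_iL_i,\qquad z\in Z,\quad t_i\in(-1/2,1/2],
\]
and under Haar measure $z,t_0,\dots,t_d$ are independent and uniform. Let $Z'$
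be the set of $z$ which arise from some $P\in E_X$. Since $P(x_i)=t_i$ modulo
$1$,
\[
\Prob(E_X)\leqslant\frac{\vert Z'\vert}{\vert Z\vert}\Big(\frac2N\Big)^{d+1}.
\]
If $z\in Z'$, then $\Vert z(y)\Vert\leqslant(d+2)/N$ for at least $c_0M$
dominated elements $y$. Put $r=1/(4(d+2)H)$. Whenever all
$\vert t_i\vert\leqslant r$, these same elements satisfy
\[
\Big\Vert z(y)+\sum_it_iL_i(y)\Big\Vert\leqslant\frac{d+2}N+(d+1)r
\leqslant\frac1H .
\]
Consequently
\[
\Prob\big(W_H\geqslant c_0M,\ \Vert P(x)\Vert\leqslant1/H\text{ for all }
x\in X\big)\geqslant\frac{\vert Z'\vert}{\vert Z\vert}(2r)^{d+1}
\gg\Big(\frac NH\Big)^{d+1}\Prob(E_X).
\]
Summing over $X$ and using \eqref{sumX} proves the lemma.
\end{proof}

\begin{proof}[Deduction of Theorem \ref{main} from Theorem \ref{wide}]
We may assume that $M\leqslant N$ is an integer. If $M<(2d+4)U^\eps/c_0$, then
trivially $\Prob(W_N\geqslant M)\ll U^{K\eps}M^{-K}$. Otherwise the choice
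$H=U^\eps N/(c_0M)$ is admissible in Lemma \ref{thicken}, and Theorem
\ref{wide} applies at every level $Y\geqslant c_0M$. We sum over the dyadic
levels $c_0M\leqslant Y\leqslant N$. Since $\kappa\geqslant d$, this gives
\[
\E\big(W_H^{d+1}1_{W_H\geqslant c_0M}\big)\ll U^{2\eps}\,\frac NH\,M^{d-\kappa}.
\]
By Lemma \ref{thicken},
\[
\Prob(W_N\geqslant M)\ll U^{2\eps}\Big(\frac HN\Big)^dM^{-\kappa-1}
\ll U^{(d+2)\eps}M^{-K}.
\]
As $\eps$ is arbitrary, the tail bound follows. Another dyadic summation gives
the bound for the $K$-th moment.
\end{proof}

\section{Proof of Theorem \ref{wide}}\label{secwide}
The analytic input is the following inequality, whose proof we postpone to
Section \ref{secdec}.

\begin{Lemma}\label{refined}
Fix an integer $\nu\geqslant1$. Let $B\geqslant2$ be an integer with
$B^\nu\geqslant U$, and let $c>0$. For each $x\in A$, let $g_x$ be a
trigonometric polynomial on $\T$ whose frequencies $k$ satisfy
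$\vert k-c\vert\leqslant cB^{-d}$, and let $w_x:\T\to(0,\infty)$ satisfy
\begin{equation}\label{slow}
w_x(t+u)\leqslant(1+cB^{-d}\vert u\vert)^2w_x(t)\qquad(t,u\in\R).
\end{equation}
Then
\[
\E\,\frac{\big\vert\sum_{x\in A}g_x(P(x))\big\vert^{2\kappa}}
{\big(\sum_{x\in A}w_x(P(x))\big)^{\kappa-1}}
\ll B\sum_{x\in A}\int_\T\frac{\vert g_x(t)\vert^{2\kappa}}{w_x(t)^{\kappa-1}}\,dt .
\]
\end{Lemma}

\noindent\emph{Remark}: The case $g_x(t)=e(t)$, $w_x=1$ is Vinogradov's mean
value theorem at the critical exponent, due to Bourgain--Demeter--Guth
\cite{BDG} and Wooley \cite{Wo}. The weights let us exploit the fact that, for
a given $P$, only a few of the terms in our sums are large.\\

Fix an integer $m\geqslant2$, large in terms of $d$ and $\eps$, and put
\[
\theta=1-\frac1m,\qquad B=\lceil U^{1/m^2}\rceil,\qquad Q=B^{(d+1)m}.
\]
We may assume that $U$ is large. As $Q\asymp U^{(d+1)/m}$, we may also assume
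that $Q^{3\kappa+2}\leqslant U^\eps$. In particular $M\geqslant Q^2N/H$. For
$\Delta>0$ write
\[
\omega_\Delta(t)=(1+\Delta\Vert t\Vert)^{-2},\qquad
S_\Delta(P)=\sum_{x\in A}\omega_\Delta(P(x)).
\]

We first cut $F_h$ into pieces of narrow frequency support. Let $h\geqslant Q$
and $\Delta=h/Q\geqslant1$. Choose a smooth $\chi$, supported in $(-1,1)$, with
$\sum_{j\in\Z}\chi(u-j)=1$. Then $F_h=\sum_{\vert j\vert\leqslant Q}g_{h,j}$,
where
\[
g_{h,j}(t)=\frac1h\sum_{k\in\Z}\widehat\phi(k/h)\chi(k/\Delta-j)e(kt).
\]
The functions $u\mapsto\widehat\phi((u+j)/Q)\chi(u)$ are uniformly bounded in
$C^2$, so Poisson summation gives
\begin{equation}\label{gbound}
g_{h,j}(t)\ll Q^{-1}\omega_\Delta(t).
\end{equation}
Put
\[
f_{h,j}(P)=\sum_{x\in A}g_{h,j}(P(x)),\qquad
\Phi_{h,j}=\vert f_{h,j}\vert^{2\kappa}S_\Delta^{1-\kappa}.
\]
If $\vert j\vert\geqslant B^d$, then Lemma \ref{refined} applies with
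$\nu=m^2$, $c=\vert j\vert\Delta$ and $w_x=\omega_\Delta$ (after complex
conjugation if $j<0$), because $\Delta\leqslant cB^{-d}$. Together with
\eqref{gbound}, it yields
\begin{equation}\label{Phimean}
\E\Phi_{h,j}\ll BNQ^{-2\kappa}\Delta^{-1}\leqslant\frac{BN}h
\qquad(B^d\leqslant\vert j\vert\leqslant Q).
\end{equation}

Now take a polynomial $P$ with $W_H(P)\geqslant M$. We claim that one of the
quantities $\Phi_{h,j}(P)$ in \eqref{Phimean} is large. Among the numbers
$h=H,H/2,H/4,\dots$, choose one which maximises $h^\theta W_h(P)$, and write
$Y=W_h(P)$. The choice of $h$ implies that
\begin{equation}\label{maximal}
Y\geqslant(H/h)^\theta M,\qquad\text{and}\qquad
W_{h'}(P)\leqslant2(h/h')^\theta Y\quad\text{for all }0<h'\leqslant H.
\end{equation}
Since $Y\leqslant N$ and $H^{1/m}\leqslant U^{1/m}\leqslant Q$, we have
$h^\theta\geqslant H^\theta M/N\geqslant Q$. Thus $h\geqslant Q$, and the
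decomposition above is available. By \eqref{maximal},
\begin{equation}\label{Sbound}
S_\Delta(P)\ll\sum_{i\geqslant0}4^{-i}W_{\Delta/2^i}(P)\ll Q^\theta Y .
\end{equation}
The low frequencies are therefore negligible. Indeed, by \eqref{gbound},
\[
\sum_{\vert j\vert<B^d}\vert f_{h,j}(P)\vert\ll B^dQ^{\theta-1}Y=Y/B .
\]
On the other hand $Y\leqslant\sum_xF_h(P(x))=\sum_jf_{h,j}(P)$. As $B$ is
large, there is some $j$ with $B^d\leqslant\vert j\vert\leqslant Q$ and
$\vert f_{h,j}(P)\vert\gg Y/Q$. From \eqref{Sbound}, \eqref{maximal} and the
inequality $\theta(\kappa+1)\geqslant1$, we obtain
\[
\Phi_{h,j}(P)\gg Q^{-3\kappa}Y^{\kappa+1}\geqslant
Q^{-3\kappa}M^{\kappa+1}\frac Hh ,
\]
which is the claim.

There are $O(Q\log U)$ possible pairs $(h,j)$. Applying Markov's inequality and
\eqref{Phimean} to each of them, we conclude that
\[
\Prob(W_H\geqslant M)\ll BQ^{3\kappa+1}(\log U)\frac NHM^{-\kappa-1}
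\ll Q^{3\kappa+2}\frac NHM^{-\kappa-1}.
\]
This proves Theorem \ref{wide}.\qed

\section{Proof of Lemma \ref{refined}}\label{secdec}
Let $\Gamma(t)=(t,t^2,\dots,t^d)$. We use the decoupling theorem in its usual
form for neighbourhoods of $\Gamma$; see \cite{De} for the equivalence of the
various formulations. For $d=1$ it follows from Plancherel's theorem.

\begin{Theorem}[Bourgain--Demeter--Guth \cite{BDG}]\label{BDG}
Let $\eta>0$ and $C\geqslant1$, and let $B\geqslant2$ be an integer. Let
$G_1,\dots,G_B$ be Schwartz functions on $\R^d$ such that $\widehat{G_i}$ is
supported within distance $CB^{-d}$ of $\Gamma([(i-1)/B,i/B])$. Then
\[
\Big\Vert\sum_iG_i\Big\Vert_{2\kappa}^{2\kappa}\ll_{d,\eta,C}B^\eta
\Big(\sum_i\Vert G_i\Vert_{2\kappa}^2\Big)^\kappa .
\]
\end{Theorem}

For an interval $I$ which meets $A$, put
\[
f_I(P)=\sum_{x\in A\cap I}g_x(P(x)),\qquad
w_I(P)=\sum_{x\in A\cap I}w_x(P(x)),\qquad
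\Phi_I=\vert f_I\vert^{2\kappa}w_I^{1-\kappa}.
\]
Divide $I=[b,b+D)$ into $B$ equal half-open intervals, and let $J$ run over
those which meet $A$. We shall show that
\begin{equation}\label{onestep}
\E\Phi_I\ll B^{1/\nu}\sum_J\E\Phi_J .
\end{equation}
The lemma follows by applying \eqref{onestep} $\nu$ times, starting from
$I=[1,1+B^\nu)$. For the final intervals have length $1$, so each contains a
single $x\in A$, and $P(x)$ is uniform on $\T$.

For $y\in\R^d$ define the real polynomial
\[
\Theta_y(x)=\frac1c\,y\cdot\Gamma\Big(\frac{x-b}D\Big),
\]
and let $v(y)=(1+d\vert y\vert B^{-d})^2$. On $I$ we have
$\vert\Theta_y\vert\leqslant d\vert y\vert/c$, so \eqref{slow} gives
\begin{equation}\label{wcompare}
v(y)^{-1}w_J(P)\leqslant w_J(P+\Theta_y)\leqslant v(y)w_J(P),
\end{equation}
and the same holds for $w_I$.

Fix a non-zero Schwartz function $\psi$ on $\R^d$ with compactly supported
Fourier transform, and put $\Psi(y)=\psi(B^{-d}y)$. For a given $P$, the
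function $y\mapsto f_J(P+\Theta_y)$ is an exponential sum whose frequencies are
of the form
\[
\frac kc\,\Gamma\Big(\frac{x-b}D\Big),\qquad x\in J,\quad
\Big\vert\frac kc-1\Big\vert\leqslant B^{-d}.
\]
Hence Theorem \ref{BDG} applies to $G_J(y)=f_J(P+\Theta_y)\Psi(y)$, with $C$
depending only on $d$. Taking $\eta=1/\nu$ and then using H\"older's
inequality, we get
\[
\Big\Vert\sum_JG_J\Big\Vert_{2\kappa}^{2\kappa}
\ll B^{1/\nu}\Big(\sum_J\Vert G_J\Vert_{2\kappa}^2\Big)^\kappa
\leqslant B^{1/\nu}w_I(P)^{\kappa-1}
\sum_J\frac{\Vert G_J\Vert_{2\kappa}^{2\kappa}}{w_J(P)^{\kappa-1}} .
\]
We divide by $w_I(P)^{\kappa-1}$ and use \eqref{wcompare} on both sides. The
result is
\[
\int_{\R^d}\Phi_I(P+\Theta_y)\,\vert\Psi(y)\vert^{2\kappa}v(y)^{1-\kappa}\,dy
\ll B^{1/\nu}\sum_J\int_{\R^d}\Phi_J(P+\Theta_y)\,
\vert\Psi(y)\vert^{2\kappa}v(y)^{\kappa-1}\,dy .
\]
Finally we average over $P$. For each $y$, the polynomial $P+\Theta_y$ has the
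same distribution as $P$, and both of the integrals
$\int\vert\Psi\vert^{2\kappa}v^{\pm(\kappa-1)}$ are positive constant multiples
of $B^{d^2}$. This gives \eqref{onestep}. The proof of Lemma \ref{refined}, and
hence of Theorem \ref{main}, is complete.\qed

\section{Proof of Theorem \ref{corr}}\label{seccorr}
In this section $A=\{a_1,\dots,a_N\}$ and $U=a_N$, so that $U^\eps$ may be
replaced by $N^\eps$. Implied constants may depend on the sequence.

The variance of $R_\ell$ is governed by short linear relations among the vectors
$\gamma(x)=(1,x,\dots,x^d)$. Our first lemma says that few elements of $A$ are
related to a given tuple. It uses decoupling for a cone, which we reduce to the
case of a curve by slicing radially, as in Pramanik--Seeger \cite{PS}.

\begin{Lemma}\label{span}
Fix $s\geqslant1$, and let $x_1,\dots,x_s\in A$ and $1\leqslant T\leqslant N^2$.
The number of $y\in A$ for which
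\[
c_y\gamma(y)=k_1\gamma(x_1)+\dots+k_s\gamma(x_s)
\]
has a solution in integers with $1\leqslant c_y\leqslant T$ and
$\vert k_i\vert\leqslant T$ is $O(N^\eps T^{s/\kappa})$.
\end{Lemma}

\begin{proof}
Fix a large $\nu$ and let $B=\lceil U^{1/\nu}\rceil+1$. Choose one $c_y$ for
each $y$ being counted. These $y$ fall into $O(B^d\log2T)$ classes, in each of
which $c\leqslant c_y\leqslant c(1+B^{-d})$ for some $c$. Let $A'$ be such a
class. By Lemma \ref{refined}, with $g_y(t)=e(c_yt)$ and $w_y=1$,
\[
\E\Big\vert\sum_{y\in A'}e(c_yP(y))\Big\vert^{2\kappa}\ll B\vert A'\vert^\kappa .
\]
The left-hand side counts the pairs of $\kappa$-tuples from $A'$ which give the
same value to $\sum_{i\leqslant\kappa}c_{y_i}\gamma(y_i)$. This sum is an
integer combination of $\gamma(x_1),\dots,\gamma(x_s)$ with coefficients
$O(T)$, so it takes $O(T^s)$ values. By Cauchy--Schwarz,
$\vert A'\vert^{2\kappa}\ll T^sB\vert A'\vert^\kappa$. Summing over the
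classes, with $\nu$ large in terms of $\eps$, gives the lemma.
\end{proof}

Since the variance involves two windows, we give each element of $A$ one of two
marks. By an \emph{$m$-tuple} we shall mean a sequence
$\bz=((x_1,\tau_1),\dots,(x_m,\tau_m))$ of distinct elements of
$A\times\{1,2\}$. Its lattice of relations is
\[
\Lambda_\bz=\Big\{\bk\in\Z^m:\ \sum_{\tau_i=1}k_i=\sum_{\tau_i=2}k_i=0,\quad
\sum_ik_ix_i^j=0\ \ (1\leqslant j\leqslant d)\Big\}.
\]
Let $\lambda_1\leqslant\lambda_2\leqslant\cdots$ be the successive minima of
$\Lambda_\bz$, with $\lambda_i=\infty$ when $i$ exceeds the rank, and let
$n_\bz(T)$ be the number of $\bk\in\Lambda_\bz$ with $\vert\bk\vert\leqslant T$.
We recall the standard estimate (see \cite[Chapter 12]{Da})
\begin{equation}\label{minima}
n_\bz(T)\asymp_m\prod_i\max(1,T/\lambda_i).
\end{equation}

Let $P_1$ and $P_2$ be random polynomials which share the coefficients
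$\alpha_1,\dots,\alpha_d$ and have independent uniform constant terms. Then
$\E\,e(\sum_ik_iP_{\tau_i}(x_i))=1_{\bk\in\Lambda_\bz}$. Say that $\bz$
\emph{occurs} if $\Vert P_{\tau_i}(x_i)\Vert\leqslant1/N$ for all $i$. We have
\begin{equation}\label{occurs}
\Prob(\bz\text{ occurs})\asymp_m N^{-m}n_\bz(N).
\end{equation}
For the upper bound, majorise each window by $F_N$. For the lower bound,
minorise it by $\max(0,1-N\Vert t\Vert)$, whose Fourier coefficients are
non-negative and are $\gg1/N$ for $\vert k\vert\leqslant N/2$, and then use
\eqref{minima}.

Call $\bz$ \emph{resonant} if $\lambda_1\leqslant N^{13/8}$, and let $Z_m$ be
the number of resonant $m$-tuples which occur.

\begin{Lemma}\label{resonant}
If $1\leqslant m\leqslant3\kappa/5+1$, then $\E Z_m\ll N^{-\delta}$ for some
$\delta=\delta(m)>0$.
\end{Lemma}

\begin{proof}
We use induction on $m$. Clearly $Z_1=0$, so let $m\geqslant2$. This forces
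$d\geqslant2$. Call a resonant $m$-tuple \emph{minimal} if it ceases to be
resonant when any one entry is deleted.

Let $W=W_N(P_1)+W_N(P_2)$. At most $mWZ_{m-1}$ non-minimal resonant tuples
occur, and $Z_{m-1}\leqslant W^{m-1}$. Splitting according to whether
$W\leqslant N^\eta$, we find that
\[
\E(WZ_{m-1})\leqslant N^\eta\,\E Z_{m-1}+N^{-\eta}\,\E W^{m+1}.
\]
Since $m+1\leqslant K$, Theorem \ref{main} gives $\E W^{m+1}\ll N^\eps$. With
$\eta=\delta(m-1)/2$, the non-minimal tuples therefore make an acceptable
contribution.

By \eqref{occurs}, it remains to bound $N^{-m}\sum n_\bz(N)$, where the sum is
over the minimal tuples. For $1\leqslant T\leqslant N^2$, we claim that
\begin{equation}\label{count}
\vert\{\bz:\lambda_1\leqslant T\}\vert\ll
\min\big(N^{m-1+\eps}T^{3/5},\ N^{m-2}T^m\big).
\end{equation}
The first bound follows from Lemma \ref{span}, with $s=m-1$, on fixing all the
entries except one which has a non-zero coefficient in the relation. For the
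second, fix the marks and one of the $O(T^m)$ non-zero vectors $\bk$. As the
coefficients belonging to each mark sum to zero, there are $i\neq i'$ with
$\tau_i=\tau_{i'}$ and $k_ik_{i'}\neq0$. The other $m-2$ entries determine
\[
k_ix_i+k_{i'}x_{i'}\qquad\text{and}\qquad k_ix_i^2+k_{i'}x_{i'}^2 .
\]
If $k_i+k_{i'}\neq0$, this leaves at most two pairs $(x_i,x_{i'})$. If
$k_i+k_{i'}=0$, it leaves at most one, because $x_i\neq x_{i'}$. This proves
\eqref{count}.

Suppose first that $\bz$ is minimal and $\lambda_2\leqslant N$, and put
$T=N^{13/8}/2$. By minimality, distinct relations of norm at most $T$ have
distinct last coordinates, so $n_\bz(T)\ll T$. But \eqref{minima} shows that
$n_\bz(T)\gg(T/N)^2n_\bz(N)$. Hence $n_\bz(N)\ll N^{3/8}$. These tuples have
$\lambda_1\leqslant N$, so by \eqref{count} they contribute
\[
\ll N^{-1+3/5+3/8+\eps}=N^{-1/40+\eps}.
\]

Suppose instead that $\lambda_2>N$, so that $n_\bz(N)\ll1+N/\lambda_1$. By
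\eqref{count} with $T=N^{13/8}$, the term $1$ contributes $O(N^{-1/40+\eps})$.
The term $N/\lambda_1$, summed over the tuples with $T/2<\lambda_1\leqslant T$,
contributes
\[
\ll\min\big(N^\eps T^{-2/5},\ N^{-1}T^{m-1}\big)\ll N^{-2/(5m)+\eps},
\]
as one sees by comparing $T$ with $N^{1/m}$. Summing over dyadic $T$ completes
the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{corr}]
The hypothesis on $\ell$ says that $m=2\ell$ is admissible in Lemma
\ref{resonant}. By Poisson summation,
\[
R_\ell(P,N,f)=N^{-\ell}\sum_{\substack{x_1,\dots,x_\ell\in A\\\text{distinct}}}\
\sum_{\substack{\bk\in\Z^\ell\\k_1+\dots+k_\ell=0}}
\widehat f\Big(\frac{k_1}N,\dots,\frac{k_{\ell-1}}N\Big)
e\Big(\sum_ik_iP(x_i)\Big).
\]
The terms with $\bk=\mathbf0$ give $\int f+O_f(1/N)$. For any fixed $C$, the
mean square of the remaining terms is
\[
\ll_{f,C}N^{-m}\sum_{\bz}\ \sum_{\bk\in\Lambda_\bz\setminus\{\mathbf0\}}
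\Big(1+\frac{\vert\bk\vert}N\Big)^{-C},
\]
where $\bz$ runs over $m$-tuples. Take $C$ large in terms of $m$. If $\bz$ is
not resonant, then every $\bk$ in the inner sum has $\vert\bk\vert>N^{13/8}$,
and so that sum is $O(1/N)$. For every $\bz$ it is $O(n_\bz(N))$, by
\eqref{minima}. In view of \eqref{occurs}, the mean square is
$O_f(N^{-1}+\E Z_m)$, and \eqref{variance} follows from Lemma \ref{resonant}.

Almost sure convergence now follows in the usual way. Put
$N_j=j^{\lceil2/\delta\rceil}$. For each pair of closed rational boxes, with one
inside the interior of the other, choose a smooth function with values in
$[0,1]$ which equals $1$ on the smaller box and vanishes outside the larger. By
\eqref{variance} and the Borel--Cantelli lemma, for almost every $P$ we have
$R_\ell(P,N_j,f)\to\int f$ for all $f$ in this countable family.

Given a box $\mathcal B$, choose $f^-$ and $f^+$ in the family (or $f^-=0$) so
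that $f^-$ is supported in the interior of $\mathcal B$ and $f^+=1$ on a
neighbourhood of the closure of $\mathcal B$. Since $N_{j+1}/N_j\to1$, for large
$j$ and $N_j\leqslant N\leqslant N_{j+1}$ we have
\[
\frac{N_j}NR_\ell(P,N_j,f^-)\leqslant R_\ell(P,N,1_{\mathcal B})
\leqslant\frac{N_{j+1}}NR_\ell(P,N_{j+1},f^+).
\]
Both $\int f^-$ and $\int f^+$ can be made arbitrarily close to the volume of
$\mathcal B$, so the theorem follows.
\end{proof}

\section{Concluding remarks}
Theorem \ref{main} determines the critical moment exactly, but we have no reason
to believe that the exponent $1/K$ in Corollary \ref{load} is the true one. The
polynomials that make the higher moments large in Appendix \ref{appB} are far
too rare to affect $\E L$. The hypothesis $p>KNU^d$ is also a real restriction
of our method. It turns congruences into equations, and we prove nothing when
the keys range over the whole field.

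The constant $3/20$ in Theorem \ref{corr} comes from the minimal tuples with two
independent short relations in Lemma \ref{resonant}. We expect \eqref{variance}
to hold for $a_n=n$ and $d\geqslant2$ whenever $2\ell\leqslant K$, but we have
not proved this.

Finally, Theorem \ref{corr} says something about gaps. Let $d\geqslant3$, let
$\ell$ be the largest integer allowed in the theorem, and let $G_N(s)$ be the
proportion of the gaps between $P(a_1),\dots,P(a_N)$ modulo $1$ which exceed
$s/N$. Apply the theorem to the boxes $(0,s]^j$ with $j<\ell$. By the Bonferroni
inequalities, every limit point of $G_N(s)$ lies between the Taylor polynomials
of $e^{-s}$ of degrees $\ell-2$ and $\ell-1$. So, for almost every $P$,
\[
\limsup_{N\to\infty}\vert G_N(s)-e^{-s}\vert\leqslant
\frac{s^{\ell-1}}{(\ell-1)!}.
\]
For fixed $s>0$ the right-hand side is $\exp(-(3/10+o(1))d^2\log d)$ as
$d\to\infty$.

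\appendix
\section{Maximum loads}\label{appA}
Here we deduce Corollary \ref{load}. In case (a), suppose that the arc of length
$1/N$ centred at $\beta_0$ contains $L$ of the points. Then
$W_N(P-\beta)\geqslant L$ whenever $\Vert\beta-\beta_0\Vert\leqslant1/(2N)$.
Therefore
\[
\E L^K\leqslant N\int_\T\E W_N(P-\beta)^K\,d\beta=N\,\E W_N^K\ll NU^\eps .
\]

In case (b), put $V(P)=\sum_{x\in A}F_N(P(x))$. The rapid decay of $\phi$ gives
\[
V(P)\ll\sum_{j\in\Z}(1+\vert j\vert)^{-2}W_N(P-j/N),
\]
so $\E V^K\ll U^\eps$ by Minkowski's inequality and Theorem \ref{main}. Let
$\overline N$ be the inverse of $N$ modulo $p$, and let $P^*$ be the polynomial
with coefficients $\overline Nb_j/p$. It is uniformly distributed on the
subgroup $(p^{-1}\Z/\Z)^{d+1}$ of $\mathcal P$.

The residues sent to the $i$-th bin form a progression of difference $N$ with at
most $p/N+1$ terms. Multiplication by $\overline N/p$ maps them into an arc of
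length $1/N$, with centre $\beta_i$ say. Hence
\[
L^K\leqslant\sum_{i=1}^NV(P^*-\beta_i)^K .
\]
Each function $P\mapsto V(P-\beta_i)^K$ is a trigonometric polynomial on
$\T^{d+1}$ whose frequencies have norm at most $KNU^d<p$. Its average over the
subgroup thus equals its average over $\mathcal P$, and so $\E L^K\ll NU^\eps$.

\section{The obstruction near the origin}\label{appB}
Both of our theorems are limited by the polynomials close to zero. This is the
phenomenon noticed by Rudnick--Sarnak \cite[Section 4]{RS} for the triple
correlations of $\alpha n^2$.

Let $A=\{1,\dots,N\}$, and let $\eta>0$ be a small constant. The event that
$\Vert\alpha_j\Vert\leqslant\eta N^{-j-1}$ for $0\leqslant j\leqslant d$ has
probability $\asymp N^{-K}$, and on this event $W_N=N$. So
$\E W_N^q\gg N^{q-K}$ for every $q>0$, and the exponent $K$ in Theorem
\ref{main} cannot be increased.

The correlation functions do not involve $\alpha_0$, so for them we may drop the
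condition with $j=0$. This leaves an event of probability $\asymp N^{1-K}$. If
$f\geqslant0$ is continuous with $f(\mathbf0)>0$, and $\eta$ is small in terms
of $f$, then $R_\ell(P,N,f)\gg N^{\ell-1}$ on this event. Hence
\[
\E\Big\vert R_\ell(P,N,f)-\int f\Big\vert^2\gg N^{2\ell-1-K}
\]
for large $N$, and the right-hand side does not tend to zero when
$2\ell\geqslant K+1$.

\end{document}
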